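\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\CC}{\mathcal C}
\newcommand{\Rep}{\mathcal R}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbb R)}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Deformations of $C^0$ foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be the fundamental group of a closed oriented surface of genus $g\ge2$. We determine the components of $\mathrm{Hom}(\Gamma,\mathrm{Homeo}_+(S^1))$, and with them the deformation classes of $C^0$ foliations transverse to the fibers of a circle bundle. Apart from the rigid actions of Matsumoto and Mann, two actions are joined by a path exactly when they have the same Euler number. In particular there are finitely many components, and every action with Euler number zero deforms to the trivial action. This answers a question of Mann and Wolff. We also construct taut $C^{1,0}$ foliations of hyperbolic 3-manifolds that are approximated by two positive contact structures with different contact invariants. This answers two questions of Kazez and Roberts.
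\end{abstract}

\maketitle

\section{Introduction}

In \cite{KR}, Kazez and Roberts study $C^{1,0}$ foliations, those whose tangent planes are only assumed to be continuous. They show that on a closed oriented 3-manifold other than $S^1\times S^2$, a taut, transversely oriented foliation of this class is a $C^0$ limit of tight contact structures of either sign. This extension of the Eliashberg--Thurston theorem \cite{ET} was found independently by Bowden \cite{B1}. For $C^2$ foliations, Vogel \cite{V} proves that, with a few exceptions, all nearby positive contact structures are isotopic. The isotopy class is then a deformation invariant, and Vogel and Bowden \cite{B2} use it to show that spaces of taut foliations can be disconnected. Kazez and Roberts ask whether this uniqueness holds for $C^{1,0}$ foliations.

The subject of this paper is the problem behind that question: to classify, up to deformation, foliations that have no transverse smoothness. We solve it for the horizontal foliations of circle bundles, and we show that the question itself has a negative answer.

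Throughout, $\Sigma$ is a closed oriented surface of genus $g\ge 2$, $\Gamma=\pi_1\Sigma$, and
$$\Rep=\mathrm{Hom}(\Gamma,\mathrm{Homeo}_+(S^1)),$$
with the topology of uniform convergence of generators. A $C^0$ foliation of an oriented circle bundle over $\Sigma$ is {\sl horizontal} if the bundle has local trivializations $U\times S^1$ in which the leaves are the sets $U\times\{z\}$. Such a foliation is determined up to bundle isomorphism by its holonomy, a point of $\Rep$. A {\sl deformation} is a path of horizontal foliations whose parallel transport varies continuously. The Euler number $e$ of the bundle is locally constant on $\Rep$, and $|e|\le 2g-2$ by the Milnor--Wood inequality. Equality holds for the {\sl Fuchsian} representations, the discrete faithful ones into $\PSL$.

\begin{definition}
A representation in $\Rep$, or a horizontal foliation with that holonomy, is {\sl geometric} if it is semiconjugate to a lift of a Fuchsian representation to a finite cover of the circle.
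\end{definition}

Lifts to the $n$-fold cover exist when $n$ divides $2g-2$. There are then $n^{2g}$ of them, and they have Euler number $\pm(2g-2)/n$. We prove that geometric representations are the only ones whose deformation class is not determined by the Euler number.

\begin{thm}\label{main}
For each integer $e$ with $|e|\le 2g-3$, the nongeometric representations with Euler number $e$ form a single component of $\Rep$. The remaining components are the semiconjugacy classes of geometric representations. Every component is path connected, and the number of components is
$$4g-5+2\sum_{n\mid 2g-2}n^{2g}.$$
\end{thm}

For example, there are $37$ components in genus two.

\begin{cor}\label{folcor}
Any two nongeometric horizontal $C^0$ foliations of a circle bundle over $\Sigma$ are joined by a deformation. In particular, every horizontal $C^0$ foliation of $\Sigma\times S^1$ deforms to the product foliation.
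\end{cor}

\begin{cor}\label{liecor}
Every representation in $\Rep$ can be deformed into a finite cover of $\PSL$. Every nongeometric representation can be deformed out of its semiconjugacy class.
\end{cor}

For representations into $\PSL$, Goldman \cite{Gol} shows that the Euler number classifies components. In $\Rep$, Matsumoto \cite{Mat} shows that the representations with $e=2g-2$ form one semiconjugacy class. Mann \cite{Ma} extends this as follows; see also \cite{B2} for smooth actions.

\begin{thm}[Mann \cite{Ma}]\label{mann}
The connected component of a geometric representation in $\Rep$ is its semiconjugacy class.
\end{thm}

She deduces that there are at least $n^{2g}+1$ components with Euler number $(2g-2)/n$ when $n>1$. Theorem~\ref{main} shows that this bound is exact. Mann and Wolff \cite{MW} prove that a representation whose semiconjugacy class is isolated is geometric, and they prove the second statement of Corollary~\ref{liecor} when $e\ne0$. They ask for the components and the path components of the space of semiconjugacy classes, and note that even finiteness was unknown. The sets in Theorem~\ref{main} are open and are unions of semiconjugacy classes, so the theorem answers their question.

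The proof does not pass through contact structures, and our second result shows why there is an obstacle to doing so. Contact structures are cooriented, as in \cite{V}.

\begin{thm}\label{nonunique}
Let $M$ be the hyperbolic manifold obtained by $k$-surgery on the figure-eight knot, with $k\ge5$ odd. There are a taut, transversely oriented $C^{1,0}$ foliation $\F$ of $M$ and two positive contact structures, with different Heegaard Floer contact invariants, such that every $C^0$ neighborhood of $T\F$ contains isotopic copies of both.
\end{thm}

Thus Questions (1) and (3) in the introduction of \cite{KR} have negative answers. The regularity is sharp: Bowden and Massoni \cite{BM} prove uniqueness for $C^1$ foliations with no invariant transverse measure, and $\F$ is homeomorphic to such a foliation.

Contact topology nevertheless supplies the plan for Theorem~\ref{main}, which has two steps. In Sections~\ref{generic} and~\ref{propagate}, we deform an arbitrary representation until a nonseparating curve has finitely many periodic points, all hyperbolic and in general position. Perturbing the generators creates curvature. We carry this curvature along leaves to a curve with attracting holonomy, where it is absorbed by an infinite product of the kind used by Mather \cite{Mather}. This is the propagation of \cite{ET,KR} run backwards; compare the ribbons of \cite{V}.

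In Sections~\ref{steep} and~\ref{classes}, we minimize the number $2n$ of periodic points. Twisting along the curve produces a new curve with fewer periodic points, unless certain finite subsets of the circle alternate. If they do, the representation deforms to an $n$-fold cover. The number $n$ plays the role of the twisting number in the classification of contact structures on circle bundles by Giroux \cite{Gi} and Honda \cite{Ho}. Bending along curves and alternation of periodic points are central in \cite{MW}, and the reduction to finite configurations of points is in the spirit of \cite{CW}. Theorem~\ref{mann} is used only to tell components apart.

Section~\ref{two} contains the proof of Theorem~\ref{nonunique} and can be read independently. We leave the following questions open.
\begin{enumerate}
\item Does Theorem~\ref{main} hold for smooth actions and smooth deformations?
\item Does a closed hyperbolic 3-manifold carry only finitely many taut $C^0$ foliations up to deformation?
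\end{enumerate}

\section{Background}\label{background}

See \cite{Ghys} for the basic theory of groups acting on the circle. Write $S^1=\R/\Z$ and $T^t(z)=z+t$. Let $G$ be the group of increasing homeomorphisms of $\R$ that commute with $T=T^1$. As a set of functions, $G$ is convex and closed under $\max$ and $\min$. For $f\in G$, the set $\Per(f)$ of periodic points of the induced circle map, and the support of $f$, are viewed either in $S^1$ or as $T$-invariant subsets of $\R$.

Set $N=2g$ and $m=2g-1$. Gluing opposite sides of a $4g$-gon gives
$$\Gamma=\langle\gamma_1,\dots,\gamma_N\mid \gamma_1\gamma_2\cdots\gamma_N=\gamma_N\cdots\gamma_2\gamma_1\rangle .$$

\begin{definition}
A tuple $x=(x_1,\dots,x_N)\in G^N$ is {\sl flat}, with Euler number $e$, if
$x_1\cdots x_N=T^e\,x_N\cdots x_1$.
\end{definition}

Flat tuples are the lifts to $G$ of the generators of representations. They form a covering space of $\Rep$ with deck group $\Z^N$. We say that a subset of $\Rep$ contains a flat tuple if it contains the corresponding representation.

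The following notation is used throughout, for any tuple, once $e$ is fixed:
$$a=x_m\cdots x_1,\qquad a'=T^{-e}x_1\cdots x_m,\qquad b=x_N,$$
and for $1\le i\le N$,
\begin{gather*}
A_i=x_{i-1}\cdots x_1,\quad A_i'=x_1\cdots x_{i-1},\quad B_i=x_{i+1}\cdots x_N,\quad B_i'=x_N\cdots x_{i+1},\\
c_i=B_iA_i^{-1},\qquad c_i'=T^e(A_i')^{-1}B_i',\qquad y_i=A_i^{-1}B_i .
\end{gather*}
Flatness is equivalent to each of the equations
\begin{equation}\label{flat}
bab^{-1}=a',\qquad x_ic_ix_i^{-1}=c_i'.
\end{equation}
The words $a,a'$ do not involve $b$, and the words $c_i,c_i',y_i$ do not involve $x_i$. The elements of $\Gamma$ represented by $y_1,\dots,y_m$ and $y_N=a^{-1}$ are the side pairings of a fundamental polygon, so they generate $\Gamma$. Put $\alpha=\gamma_m\cdots\gamma_1$.

Two substitutions preserve flatness and $e$. A {\sl twist} replaces $b$ by $ba^L$, with $L\in\Z$. The {\sl shift} replaces $x$ by $(x_2,\dots,x_N,x_1^{-1})$, and has order $2N$. A {\sl basis} is a generating tuple of $\Gamma$ obtained from $(\gamma_1,\dots,\gamma_N)$ by twists and shifts. We use the same notation for every basis. For $i\le m$, a twist replaces $y_i$ by $y_ia^L$. Also, $i$ shifts produce
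\begin{equation}\label{shift}
(x_{i+1},\dots,x_N,x_1^{-1},\dots,x_i^{-1}),\quad\text{whose word $a$ equals }T^{-e}c_i'.
\end{equation}

Call $f\in G$ {\sl Morse--Smale} if $\Per(f)\subset S^1$ is finite and nonempty, and each periodic point is attracting or repelling.

\begin{lemma}\label{conj}
Let $f,f'$ be Morse--Smale. Fix an increasing bijection between their attracting periodic points in $\R$ that commutes with $T$ and conjugates $f$ to $f'$.
\begin{enumerate}
\item Its extensions $h\in G$ with $hfh^{-1}=f'$ form a nonempty path connected set. If $f$ and $f'$ are bi-Lipschitz, then some such $h$ is locally bi-Lipschitz off $\Per(f)$.
\item If $f$ and $f'$ move in paths along which the periodic points move continuously, without merging or being created, then any such $h$ continues to a path of conjugacies.
\end{enumerate}
\end{lemma}

\begin{proof}
Repelling points alternate with attracting points, so the bijection matches them too, and it matches the {\sl gaps}, the components of the complements of the periodic sets. Let $p/q$ be the translation number in lowest terms. Choose one gap from each $\langle f,T\rangle$-orbit, and in it a fundamental interval for $T^{-p}f^q$. A conjugacy is freely determined by increasing homeomorphisms from these intervals onto fundamental intervals for $T^{-p}(f')^q$ in the matching gaps. These choices form a path connected space, may be taken affine, and can be made continuously in a parameter $t$. Then $h_t(z)$ is continuous in $t$ wherever $z$ is not periodic. Since the $h_t$ are monotone, $h_t$ is a path in $G$.
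\end{proof}

An action with no finite orbit has a unique minimal set. This set is infinite and lies in the closure of every orbit.

\begin{lemma}\label{minimal}
Let $C$ be a path component of $\Rep$ that does not contain the trivial representation. Then no member of $C$ has a finite orbit, and some member of $C$ is minimal and preserves no probability measure.
\end{lemma}

\begin{proof}
Representations by rotations form a torus and $\mathrm{Homeo}_+(S^1)$ is path connected, so no member of $C$ is conjugate to one of them.

Suppose $\rho$ has a finite orbit. Conjugate this orbit to $\frac1k\Z/\Z$, and let $\rho_0$ be the action by rotations that agrees with $\rho$ on it. Compress each interval $[j/k,(j+1)/k]$ affinely onto $[j/k,(j+t)/k]$. Act by the compressed copy of $\rho$ on these intervals and by $\rho_0$ elsewhere. This is a path from $\rho$ to $\rho_0$, so $\rho\notin C$.

Now let $\rho\in C$. Collapsing the intervals complementary to the minimal set gives a continuous semiconjugacy to a minimal action $\rho_1$. Lift it to $h:\R\to\R$. The conjugates of $\rho$ by $(1-t)\id+th$ converge to $\rho_1$ as $t\to1$, so $\rho_1\in C$. A minimal action that preserves a probability measure is conjugate to an action by rotations.
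\end{proof}

\section{Generic holonomy}\label{generic}

General position is hard to arrange by perturbation while keeping a tuple flat. In this section we describe a class of homeomorphisms for which it holds for algebraic reasons. Identify $S^1$ with $\R P^1$ so that rotations are M\"obius transformations.

\begin{lemma}
There are a free subgroup $\Lambda<\PSL$ with no parabolic elements and a surjective homomorphism $\pi:\Lambda\to\Gamma$ all of whose fibers are dense in $\PSL$.
\end{lemma}

\begin{proof}
For each nontrivial word $w$ in $N$ letters, the equation $\operatorname{tr}^2w=4$ defines an analytic subset of $\PSL^N$. It is proper, as Schottky groups show. By Baire's theorem, some tuple with elliptic first entry avoids all these subsets. It freely generates a group $\Lambda$ without parabolics. The closure of $\Lambda$ properly contains a conjugate of the rotation group, so it is $\PSL$. Let $\pi$ be any surjection to $\Gamma$. Its kernel is nontrivial, and the closure of the kernel is normal in the simple group $\PSL$. Hence the kernel and its cosets are dense.
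\end{proof}

Fix $\Lambda$ and $\pi$.

\begin{definition}
An element of $G$ has {\sl type} $\gamma\in\Gamma$ if $S^1$ is a finite union of arcs on each of which it acts as an element of $\pi^{-1}(\gamma)$.
\end{definition}

Types multiply under composition. The maximum and minimum of two elements of type $\gamma$ have type $\gamma$, since distinct M\"obius maps agree at only finitely many points. Piecewise smooth maps are called {\sl $C^1$ close} if their values and their one-sided derivatives are uniformly close.

\begin{lemma}\label{types}
\begin{enumerate}
\item Every smooth diffeomorphism in $G$ is arbitrarily $C^1$ close to elements of any given type. In particular, each type is dense in $G$.
\item If $f$ has type $\gamma\ne1$, then its periodic points are hyperbolic, and hence finite in number.
\item Elements whose types do not commute have no common periodic point.
\end{enumerate}
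\end{lemma}

\begin{proof}
(1) Let $f$ be smooth. Fix a small $\eta>0$, and then a very fine partition of the circle. On each arc use the M\"obius map that agrees with $f$ at both ends and has $1+\eta$ times its derivative at the left end. At the right end the ratio of derivatives is close to $(1+\eta)^{-1}$, and along the arc it is $1+O(\eta)$. The graphs of consecutive pieces cross transversely. They therefore still cross near the partition points after each piece is moved slightly into $\pi^{-1}(\gamma)$.

(2) The stabilizer in $\Lambda$ of a point of $S^1$ is solvable and free, hence cyclic. At a fixed point of $f^q$, the left and right germs of $f^q$ are thus powers $\lambda^j,\lambda^k$ of a single element, and $\pi(\lambda)^j=\gamma^q=\pi(\lambda)^k$. Since $\Gamma$ is torsion free, $j=k$ and $\lambda^j\ne1$. This element has a fixed point and is not parabolic, so it is hyperbolic.

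(3) Suppose that elements of nontrivial types $\gamma,\gamma'$ share a periodic point. Its stabilizer in $\Lambda$ is cyclic, so nontrivial powers of $\gamma$ and $\gamma'$ commute. Centralizers of nontrivial elements of $\Gamma$ are cyclic, so $\gamma$ and $\gamma'$ commute.
\end{proof}

\begin{definition}
A flat tuple is {\sl generic} for the basis $(\gamma_1,\dots,\gamma_N)$ if $x_i$ has type $\gamma_i$ for $1\le i\le m$ and $a$ has a periodic point. Its {\sl complexity} is the number of attracting periodic points of $a$ in $S^1$.
\end{definition}

No regularity is required of $b$. For a generic tuple, $a$ and $a'$ are bi-Lipschitz and Morse--Smale, with hyperbolic periodic points.

\begin{lemma}\label{disjoint}
If $x$ is generic and $i\le m$, then $y_i(\Per(a))\cap\Per(a)=\emptyset$.
\end{lemma}

\begin{proof}
Let $y_i$ represent $\zeta\in\Gamma$. By \eqref{flat}, $y_iay_i^{-1}$ is the conjugate of $a'$ by $A_i^{-1}x_{i+1}\cdots x_m$, so it has type $\zeta\alpha\zeta^{-1}$. If this commuted with $\alpha$, then $\zeta$ would preserve the axis of $\alpha$ in the hyperbolic plane, and the two would lie in a cyclic subgroup. But they are linearly independent in $H_1(\Sigma)$. Now apply Lemma~\ref{types}(3).
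\end{proof}

\begin{lemma}\label{stable}
Let $x$ be flat, with $x_1,\dots,x_m$ smooth diffeomorphisms. Suppose $a$ and $a'$ have periodic points, all hyperbolic. Along the linear path from $x_1,\dots,x_m$ to any sufficiently $C^1$ close piecewise smooth maps, the periodic points of $a$ and $a'$ move continuously, their number is constant, and $b$ can be continued so that the tuple remains flat.
\end{lemma}

\begin{proof}
Near each periodic point, the one-sided derivatives of the return map stay on the same side of $1$. So that point persists uniquely, and no periodic points appear elsewhere. Apply Lemma~\ref{conj}(2).
\end{proof}

\section{Propagation of curvature}\label{propagate}

This section is devoted to the following result.

\begin{thm}\label{existgeneric}
Every path component of $\Rep$ contains a tuple that is generic for some basis.
\end{thm}

We first find a curve whose holonomy can absorb curvature.

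\begin{lemma}\label{findcurve}
Let $C$ be a path component that does not contain the trivial representation. For some basis, $C$ contains a flat tuple for which $\Per(a)$ is nonempty and does not contain the minimal set.
\end{lemma}

\begin{proof}
Call an element of $\Gamma$ {\sl principal} if it is conjugate to the element $\alpha$ of some basis. By \eqref{flat} and \eqref{shift}, the words $y_ia^L$ with $i\le m$ represent principal elements. It suffices to find a principal element with the stated property. Let $\rho\in C$ be minimal with no invariant measure, as in Lemma~\ref{minimal}. We are done if some principal element acts with infinite order and has a periodic point.

Suppose that, for some basis, $a$ has irrational translation number $\theta$. There is a continuous nondecreasing $h:\R\to\R$, commuting with $T$, with $h\circ a=h+\theta$. The measure $dh$ is not invariant under $\Gamma$, so $\Delta=h\circ y_i-h$ is nonconstant for some $i\le m$. Choose integers $k,L$ with $-k-L\theta$ in the interior of the range of $\Delta$, and let $f=T^ky_ia^L$. Then $h\circ f-h=\Delta\circ a^L+L\theta+k$ takes both signs, and hence so does $f-\id$. Thus $f$ has a fixed point and acts on the circle with infinite order.

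In the remaining case all principal elements act with finite order. Conjugate so that $a$ is a translation. Let $E\subset S^1$ be a finite $a$-invariant set containing an orbit of $y_1$. Choose $f\in G$, commuting with $a$, with $f\ge\id$ and with equality exactly on $E$. Replacing $b$ by $b\circ((1-t)\id+tf)$ gives a path of flat tuples, at the end of which $y_1$ has become $y_1f$. If $y_1^k=T^l$, then $(y_1f)^k\ge T^lf$, and $(y_1f)^k=T^l$ on the chosen orbit. So $\Per(y_1f)$ is a nonempty subset of $E$. The new representation lies in $C$, so its minimal set is infinite.
\end{proof}

The {\sl curvature} of a tuple $x\in G^N$ is
$$\kappa=T^{-e}(x_N\cdots x_1)^{-1}x_1\cdots x_N=a^{-1}b^{-1}a'b.$$
Given $\varphi\in G$, replace $x_i$ by $x_iB_i\varphi^{-1}B_i^{-1}$. This multiplies $x_1\cdots x_N$ on the right by $\varphi^{-1}$, and $x_N\cdots x_1$ on the right by $y_i\varphi^{-1}y_i^{-1}$. Its effect is therefore
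\begin{equation}\label{move}
\kappa\longmapsto (y_i\varphi y_i^{-1})\,\kappa\,\varphi^{-1},\qquad
a\longmapsto\begin{cases}a\,(y_i\varphi^{-1}y_i^{-1})& i\le m,\\ a& i=N.\end{cases}
\end{equation}

\begin{prop}\label{makegeneric}
Let $x^0$ be a flat tuple with no finite orbit. Suppose that the periodic set of $a^0=a(x^0)$ is nonempty and does not contain the minimal set. Then a path of flat tuples joins $x^0$ to a generic tuple.
\end{prop}

\begin{proof}
{\sl Step 1: an attracting arc.} Let $q$ be the period of the periodic points of $a^0$, and let $w$ be a nonperiodic point of the minimal set. The forward iterates of $w$ under $(a^0)^q$ converge monotonically to a periodic point $o$. Let $O$ be the $a^0$-orbit of $o$. Let $I$ be a closed arc that ends at $o$, has $w$ and its forward iterates in its interior, and contains no other periodic point. The arcs $(a^0)^k(I)$, $0\le k<q$, are disjoint. Call their union $I^*$. Choose an open arc $W\ni w$ whose closure lies in the interior of $I$ and is moved off itself by $(a^0)^q$. Every orbit of $\Gamma$ meets $W$.

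Apply Lemma~\ref{types}(1) to a diffeomorphism with hyperbolic periodic points and the same translation number as $a^0$. This gives an element $a_*$ of type $\alpha$ with that translation number and an attracting periodic orbit. On a one-sided neighborhood of this orbit, $a_*$ is conjugate to $a^0|_{I^*}$. The conjugacy preserves cyclic order, so it extends to the circle. Conjugating $x^0$, we may assume that $a^0=a_*$ on $I^*$.

\smallskip
{\sl Step 2: routes to $W$.} Form the graph with vertex set $S^1$ and an edge from $z$ to $y_i^0(z)$ for each $z$ and $i$, where $y_i^0=y_i(x^0)$. Call this edge {\sl forbidden} if $i\le m$ and $y_i^0(z)\in O$, and {\sl allowed} otherwise. Edges may be crossed in either direction. We claim that every point is joined to $W$ by allowed edges.

Suppose $X$ is a finite component of the graph of allowed edges. It is invariant under $y_N^0=(a^0)^{-1}$, so it contains $O$ or misses $O$. In the first case $y_i^0(X)\subset X$ for all $i$, and in the second $(y_i^0)^{-1}(X)\subset X$ for all $i$. Either way $X$ is invariant under $\Gamma$, a contradiction. So every component is infinite. By compactness there is a $D$ such that every point is within $D$ edges of $W$ in the full graph. Only finitely many points are within $D$ edges of $O$. Each component therefore contains a point that is not, and a shortest path from that point to $W$ is allowed. This proves the claim.

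Set $U_0=W$ and run repeatedly through the letters $y_1^{\pm1},\dots,y_N^{\pm1}$. If $y$ is the letter at stage $k$, let $V_k$ be the set of $z$ such that $y^0(z)\in U_k$ and the corresponding edge is allowed. Set $U_{k+1}=U_k\cup V_k$. These sets are open and cover $S^1$, so $U_\ell=S^1$ for some $\ell$.

\smallskip
{\sl Step 3: moving the curvature.} Call a tuple {\sl typed} if $x_i$ has type $\gamma_i$ for all $i\le N$. Its curvature then has type $1$. For $k=\ell,\dots,0$ we construct a continuous map $R_k$ from a neighborhood of $x^0$ in $G^N$ to $G^N$, a compact set $C_k\subset U_k$, and a neighborhood $O_k$ of $O$, such that
\begin{enumerate}
\item $R_k(x^0)=x^0$, and $R_k$ takes typed tuples to typed tuples,
\item the curvature of $R_k(x)$ is supported in $C_k$, and
\item $a(R_k(x))=a(x)$ on $O_k$.
\end{enumerate}
Take $R_\ell$ to be the identity and $C_\ell=O_\ell=S^1$.

Given $R_{k+1}$, choose a compact $L\subset V_k$ whose interior contains $C_{k+1}\setminus U_k$. Choose $\psi\ge\id$ of type $1$, with compact support in $V_k$ and with $\psi>\id$ on $L$. To obtain $\psi$, take an element of type $1$ that is greater than $\id$ on $L$ and less than $\id$ near $S^1\setminus V_k$, and form its maximum with $\id$. Let $\kappa$ be the curvature of $R_{k+1}(x)$, and put
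$$\varphi=\max(\psi^{-1},\min(\kappa,\psi)).$$
This depends continuously on $x$, is the identity when $x=x^0$, and has type $1$ when $x$ is typed. It is supported in $C_{k+1}\cap\supp\psi$. For $x$ near $x^0$ it equals $\kappa$ on $L$.

Let $y$ be the letter at stage $k$, evaluated on $R_{k+1}(x)$. Define $R_k(x)$ by applying the move \eqref{move} to $R_{k+1}(x)$, using $\varphi$ if $y=y_i$ and using $y\varphi^{-1}y^{-1}$ if $y=y_i^{-1}$. The new curvature is, respectively,
$$(y\varphi y^{-1})(\kappa\varphi^{-1})\qquad\text{or}\qquad(\varphi^{-1}\kappa)(y\varphi y^{-1}).$$
For $x$ near $x^0$, the factor $y\varphi y^{-1}$ is supported in a fixed compact subset of $U_k$. The other factor is the identity outside $C_{k+1}$, and also on $\kappa(L)$ or on $L$. Both of these contain a fixed neighborhood of $C_{k+1}\setminus U_k$. This gives (2). The map $a$ changes only if $i\le m$, and then only on $y(\supp\psi)$ or on $\supp\psi$, respectively. Since the edges used are allowed, these sets miss a fixed neighborhood of $O$ for $x$ near $x^0$. This gives (3), and (1) is clear.

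\smallskip
{\sl Step 4: absorbing the curvature.} Choose $a_-<a^0<a_+$ of type $\alpha$ and close to $a^0$. Then $\max(a_-,\min(a_*,a_+))$ has type $\alpha$, is close to $a^0$, and equals $a^0$ on $I^*$. Approximate $x^0_2,\dots,x^0_N$ by elements of types $\gamma_2,\dots,\gamma_N$, and interpolate linearly in the coordinates $(a,x_2,\dots,x_N)$ on $G^N$. We obtain a path $x^t$, $0\le t\le1$, in an arbitrarily small neighborhood of $x^0$, with $x^1$ typed and $a(x^t)=a^0$ on $I^*$.

Let $a_t,a_t',b_t,\kappa_t$ belong to $R_0(x^t)$. If the neighborhood is small enough, then the arcs $a_t^k(I)$, $0\le k<q$, are disjoint, and $a_t^q$ fixes $o$, moves every other point of $I$ toward $o$, and moves $\overline W$ off itself. Indeed, $a_t=a^0$ on $I^*\cap O_0$, and away from $o$ these conditions are open. So the arcs $a_t^k(\overline W)$, $k\ge0$, are disjoint. Their lengths tend to zero uniformly in $t$, by Dini's theorem applied to the nested arcs $a_t^{qk}(I)$. Since $\kappa_t$ is supported in $W$,
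$$h_t=\prod_{k\ge1}a_t^k\,\kappa_t\,a_t^{-k}$$
is a path in $G$ with $h_0=\id$. It satisfies $a_t^{-1}h_ta_t=\kappa_th_t$. Hence
$$h_ta_th_t^{-1}=a_t\kappa_t=b_t^{-1}a_t'b_t.$$
Replacing $b_t$ by $b_th_t$ thus turns $R_0(x^t)$ into a path of flat tuples. At $t=1$ the first $m$ entries have the required types and $o$ is periodic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{existgeneric}]
By Lemmas~\ref{minimal} and~\ref{findcurve} and Proposition~\ref{makegeneric}, only the path component of the trivial representation remains. It contains a tuple $(f,\dots,f,\id)$ with $f$ a hyperbolic M\"obius map. Apply Lemmas~\ref{types}(1) and~\ref{stable}.
\end{proof}

\section{Steep holonomy}\label{steep}

After many twists, the graph of $b$ is close to a staircase. In this section we show that the path component can be recovered from the staircase. The method is to treat $b$ as a free parameter and to solve \eqref{flat} for $x_i$ instead.

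\begin{definition}
A {\sl marking} $\mu$ of {\sl order} $n$ and Euler number $e$ consists of bi-Lipschitz elements $x_1,\dots,x_m$ of $G$ and strictly increasing sequences $r=(r_j)_{j\in\Z}$ and $s=(s_j)_{j\in\Z}$ such that, for some integer $d$,
$$r_{j+n}=r_j+1,\quad s_{j+n}=s_j+1,\quad a(r_j)=r_{j+d},\quad a'(s_j)=s_{j+d}.$$
Its {\sl diagram} is the collection of sequences
$$r^i=x_i\cdots x_1(r)\quad(0\le i\le m),\qquad s^i=x_i\cdots x_m(s)\quad(1\le i\le m+1).$$
Thus $r^0=r$, $s^{m+1}=s$, and $x_i$ carries $(r^{i-1},s^{i+1})$ to $(r^i,s^i)$. For $1\le i\le m$, the marking is {\sl $i$-separated} if $r^{i-1}$ and $s^{i+1}$ have no common term. It is {\sl $i$-interlaced} if, in addition, their terms alternate.
\end{definition}

Fix an $i$-separated marking. Define $\sigma:\Z\to\Z$ by either of the equivalent conditions
$$r^{i-1}_{\sigma(j)}<s^{i+1}_j<r^{i-1}_{\sigma(j)+1},\qquad r^{i}_{\sigma(j)}<s^{i}_j<r^{i}_{\sigma(j)+1}.$$
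It induces a map of $\Z/n$, which is a bijection exactly when the marking is $i$-interlaced.

For $\beta\in G$, form $c_i$ and $c_i'$ from the tuple $(x_1,\dots,x_m,\beta)$. Each can be written $P\beta Q$, as follows.
$$
\begin{array}{lll}
c_i: & P=x_{i+1}\cdots x_m,\ \ Q=A_i^{-1}, & Q(r^{i-1}_j)=r_j,\ \ P(s_j)=s_j^{i+1};\\[3pt]
c_i': & P=T^e(A_i')^{-1},\ \ Q=x_m\cdots x_{i+1}, & Q(r^i_j)=r_{j+d},\ \ P(s_{j+d})=s^i_j .
\end{array}
$$
In both cases $QP(s)$ is disjoint from $r$. Let $K$ be the closed $\delta$-neighborhood of the union of the two sets $QP(s)$, and let $K'$ be that of the union of the two sets $(QP)^{-1}(r)$. Take $\delta$ so small that $K$ misses $r$ and $K'$ misses $s$.

\begin{definition}
An element $\beta\in G$ is {\sl $(\delta,\epsilon)$-steep} if
\begin{enumerate}
\item $\beta([r_j+\epsilon,r_{j+1}-\epsilon])\subset(s_j-\epsilon,s_j+\epsilon)$ for all $j$, and
\item $\beta$ is $\epsilon$-Lipschitz on each component of $K$, and $\beta^{-1}$ is $\epsilon$-Lipschitz on each component of $K'$.
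\end{enumerate}
\end{definition}

For example, let $\beta_\eta$ be the piecewise linear map whose graph has vertices $(r_j+\eta,s_j-\eta)$ and $(r_{j+1}-\eta,s_j+\eta)$. It is $(\delta,\epsilon)$-steep for all sufficiently small $\eta$. Smoothing its corners and applying Lemma~\ref{types}(1) gives steep elements of any type.

\begin{prop}\label{steepprop}
Let $\mu$ be $i$-separated, fix $\delta$ as above, and let $\epsilon$ be sufficiently small.
\begin{enumerate}
\item If $\beta$ is steep, then $c_i$ and $c_i'$ are Morse--Smale. Their attracting periodic points are indexed by the integers $j$ that are periodic for $\sigma$ modulo $n$, and lie within $O(\epsilon)$ of $s_j^{i+1}$ and $s^i_j$, respectively. There is a conjugacy $h$ from $c_i$ to $c_i'$ that matches points with the same index.
\item The flat tuples $(x_1,\dots,x_{i-1},h,x_{i+1},\dots,x_m,\beta)$ obtained in this way lie in a single path component $\CC_i(\mu)$ of the space of flat tuples. This component does not depend on $\delta$ or $\epsilon$.
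\item $\CC_i(\mu)$ is constant along any path of $i$-separated markings with bounded bi-Lipschitz constants.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Consider $f=c_i=P\beta Q$; the argument for $c_i'$ is the same. Let $\lambda$ bound the Lipschitz constants of $P^{\pm1}$ and $Q^{\pm1}$. Let $U_j$ and $V_j$ be the closed $\lambda\epsilon$-neighborhoods of $r_j^{i-1}$ and $s_j^{i+1}$. Take $\epsilon$ so small that these intervals are pairwise disjoint, $Q(V_j)\subset K$, $P^{-1}(U_j)\subset K'$, and $\lambda^2\epsilon<1$.

The map $f$ sends the interval between $U_j$ and $U_{j+1}$ into $V_j$, and $f^{-1}$ sends the interval between $V_{j-1}$ and $V_j$ into $U_j$. Hence $f$ contracts $V_j$ into $V_{\sigma(j)}$, and $f^{-1}$ contracts each $U_j$ into some $U_k$, with $k$ independent of $\beta$. Every periodic orbit lies in $\bigcup V_j$ or in $\bigcup U_j$. The contraction principle now describes the periodic points and shows that they depend continuously on $\beta$. The same map $\sigma$ governs $c_i$ and $c_i'$, so Lemma~\ref{conj} provides $h$.

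(2) The tuples are flat by \eqref{flat}. By Lemma~\ref{conj}, it suffices to show that the steep elements form a path connected set. Let
$$D=\bigcup_j\,[r_j+\epsilon,r_{j+1}-\epsilon],\qquad D'=\bigcup_j\,[s_{j-1}+\epsilon,s_j-\epsilon].$$
For small $\epsilon$ we have $K\subset D$ and $K'\subset D'$. Condition (1) of the definition is equivalent to $\beta^{-1}([s_{j-1}+\epsilon,s_j-\epsilon])\subset(r_j-\epsilon,r_j+\epsilon)$ for all $j$. The graph of a steep map thus consists of the arcs determined by $\beta|_D$, the arcs determined by $\beta^{-1}|_{D'}$, and arbitrary increasing arcs joining them. The conditions on $\beta|_D$ and on $\beta^{-1}|_{D'}$ are convex. To join two steep maps, interpolate these restrictions linearly, and interpolate the joining arcs linearly after rescaling each to the unit square. Finally, $\beta_\eta$ is steep for any two choices of $(\delta,\epsilon)$ once $\eta$ is small.

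(3) The numbers $\delta$, $\epsilon$ and $\eta$ can be chosen uniformly along the path. Use $\beta_\eta$ and Lemma~\ref{conj}(2).
\end{proof}

Let $x$ be a flat tuple with $x_1,\dots,x_m$ bi-Lipschitz and $a$ Morse--Smale. It determines a marking: $r$ lists the repelling periodic points of $a$, and $s_j$ is the image under $b$ of the attracting periodic point between $r_j$ and $r_{j+1}$.

\begin{prop}\label{twist}
Let $x$ be generic, with marking $\mu$. For each $i\le m$, $\mu$ is $i$-separated and $x\in\CC_i(\mu)$.
\end{prop}

\begin{proof}
In the two cases above, $QPb$ equals $y_i$ and $ay_ia^{-1}$. By Lemma~\ref{disjoint}, $QP(\Per(a'))$ is disjoint from $\Per(a)$ in both cases. So $\mu$ is $i$-separated, and for small $\delta$ the set $K$ misses $\Per(a)$ and $K'$ misses $\Per(a')$.

By Lemma~\ref{conj}(1), we may assume that $b$ is locally bi-Lipschitz off $\Per(a)$. Let $f=T^{-p}a^q$ and $f'=T^{-p}(a')^q$, where $p/q$ is the translation number. By the same lemma, we may replace $b$ by
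$$\beta=bf^L=(f')^Lb.$$
The set $b(K)$ is compact modulo $T$ and lies in the basins of the attracting fixed points of $f'$. These points are hyperbolic, so the derivative of $(f')^L$ tends to zero uniformly on $b(K)$ as $L\to\infty$. The same holds for $f^{-L}$ on $b^{-1}(K')$. Also, $\beta$ converges to $s_j$ uniformly on compact subsets of $(r_j,r_{j+1})$. Hence $\beta$ is steep for large $L$.

The tuple $(x_1,\dots,x_m,\beta)$ is flat, so $x_i$ conjugates $c_i$ to $c_i'$. It sends $s_j^{i+1}$ to $s^i_j$, so for small $\epsilon$ it matches attracting points with the same index. The tuple therefore lies in $\CC_i(\mu)$.
\end{proof}

\begin{cor}\label{reduce}
Let $C$ be a path component of $\Rep$. For every basis $C$ contains a generic tuple, and the least complexity $n(C)$ of such a tuple does not depend on the basis. The marking of a generic tuple in $C$ of complexity $n(C)$ is $i$-interlaced for all $i\le m$.
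\end{cor}

\begin{proof}
Let $x$ be a generic tuple in $C$ of complexity $n$, and fix $i\le m$. In Proposition~\ref{steepprop}, choose $\beta$ of type $\gamma_N$. By Proposition~\ref{twist}, the resulting flat tuple lies in $C$. By \eqref{shift}, it becomes generic after $i$ shifts. Its complexity is then the number of periodic points of $\sigma$ on $\Z/n$. This number is at most $n$, with equality only if the marking is $i$-interlaced.

Thus a shift does not increase the least complexity, which we take to be $\infty$ if there is no generic tuple. Since the shift has finite order, it preserves the least complexity. So does a twist, as it leaves $x_1,\dots,x_m$ unchanged. The common value is finite by Theorem~\ref{existgeneric}. The last statement now follows from the first paragraph.
\end{proof}

\section{Deformation classes}\label{classes}

Call a marking {\sl interlaced} if it is $i$-interlaced for every $i$. Its diagram then satisfies
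\begin{equation}\label{diagram}
\begin{gathered}
r^m_j=r^0_{j+d},\qquad s^1_j=s^{m+1}_{j+d}+e,\\
r^{i-1}_{j+k_i}<s^{i+1}_j<r^{i-1}_{j+k_i+1},\qquad r^{i}_{j+k_i}<s^{i}_j<r^{i}_{j+k_i+1}
\end{gathered}
\end{equation}
for some integers $k_1,\dots,k_m$. For fixed $n,d,e,k_i$, the solutions of \eqref{diagram} form a convex set. Each solution is the diagram of a marking, obtained by defining $x_i$ by linear interpolation between its prescribed values. The markings with a given diagram also form a convex set. By Proposition~\ref{steepprop}(3), $\CC_1(\mu)$ depends only on the integers $n,d,e,k_i$.

\begin{lemma}\label{orderone}
An interlaced marking of order one has $|e|\le 2g-2$. For such markings, the image $C(e)$ of $\CC_1(\mu)$ in $\Rep$ is a path component that depends only on $e$.
\end{lemma}

\begin{proof}
Put $u_i=s_0^{i+1}-r^{i-1}_{k_i}$ and $v_i=s^i_0-r^i_{k_i}$. These numbers lie in $(0,1)$. Since $r^i_k=r^i_0+k$,
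\begin{equation}\label{sum}
\sum_{i=1}^m(v_i-u_i)=(s^1_0-s^{m+1}_0)-(r^m_0-r^0_0)=e.
\end{equation}
Hence $|e|\le m-1=2g-2$.

Each sequence of the diagram projects to a single point of $S^1$, and the superscripts can then be read modulo $m$. In $S^1$,
$$s^i=r^i+v_i,\qquad r^{i+1}=r^{i-1}+u_i-v_{i+1}.$$
Because $m$ is odd, these equations determine all the points from $r^0$ and $(u,v)$. They are consistent for every $(u,v)\in(0,1)^{2m}$ that satisfies \eqref{sum}. The projected diagrams with Euler number $e$ therefore form the product of a circle and a convex set, which is path connected. Paths of projected diagrams lift to paths of markings. Finally, changing the lifts $x_i$, or reindexing $r$ or $s$, changes the entries of the tuples in Proposition~\ref{steepprop} only by powers of $T$. The lemma follows from Proposition~\ref{steepprop}(3).
\end{proof}

For $\bar f\in G$, define its {\sl $n$-fold lift} by $f(z)=\bar f(nz)/n$. This operation takes flat tuples with Euler number $ne$ to flat tuples with Euler number $e$. With the sequences divided by $n$, it takes a marking $\bar\mu$ of order one to a marking $\mu$ of order $n$. It takes $\beta_\eta$ to $\beta_{\eta/n}$, and hence maps $\CC_1(\bar\mu)$ into $\CC_1(\mu)$.

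Fix Fuchsian representations $\rho_\pm$ with Euler numbers $\pm(2g-2)$.

\begin{prop}\label{list}
Every path component $C$ of $\Rep$ either equals $C(e)$ for some $e$ with $|e|\le2g-3$, or contains a lift of $\rho_+$ or $\rho_-$ to a finite cover of the circle.
\end{prop}

\begin{proof}
Let $e$ be the Euler number of $C$ and let $n=n(C)$. By Corollary~\ref{reduce} and Proposition~\ref{twist}, $C$ is the image of $\CC_1(\mu)$ for an interlaced marking $\mu$ of order $n$.

Replacing every sequence $(z_j)$ of a diagram by $(z_{j+1}-1/n)$ is an affine self-map of the set of solutions of \eqref{diagram}, and its $n$th power is the identity. Averaging an orbit gives a solution in which every sequence is an arithmetic progression with step $1/n$. The corresponding piecewise linear maps commute with $T^{1/n}$. So we may assume that $\mu$ is the $n$-fold lift of an interlaced marking $\bar\mu$ of order one and Euler number $ne$. By Lemma~\ref{orderone}, $|ne|\le 2g-2$.

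If $n=1$, then $C=C(e)$. This applies in particular to the path components of $\rho_\pm$, so $\rho_\pm\in C(\pm(2g-2))$. Consequently, if $|ne|=2g-2$, then $\CC_1(\bar\mu)$ contains a tuple lying over $\rho_+$ or $\rho_-$, and $C$ contains its $n$-fold lift.

It remains to rule out the case $n\ge2$ and $|ne|<m-1$. In this case equation \eqref{sum} for $\bar\mu$ has a solution with $u_m=v_m=0$ and all other entries in $(0,1)$. Move $(u,v)$ to this solution along a segment, using piecewise linear maps. The ratio $v_m/u_m$ is constant along the way, so the bi-Lipschitz constants stay bounded. Since $m>1$, the markings remain $1$-separated, including the final one.

Keeping the final diagram, change the maps $\bar x_i$ linearly into M\"obius maps. This is possible because each is prescribed at only one or two points of the circle. The points $\bar r^0$ and $\bar s^2$ at which $\bar x_1$ is prescribed are distinct. By precomposing with a hyperbolic map fixing both, we may choose $\bar x_1$ with arbitrarily large derivative at $\bar r^0$ and arbitrarily small derivative at $\bar s^2$. Then $\bar a$ is hyperbolic with repelling point $\bar r$, and $\bar a'$ is hyperbolic with attracting point $\bar s$. Both have translation number $d$.

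Take the $n$-fold lift, and choose $b$ by Lemma~\ref{conj}. We obtain a flat tuple $x$ that satisfies the hypotheses of Lemma~\ref{stable}. Its marking $\mu'$ is $1$-separated, $\CC_1(\mu')=\CC_1(\mu)$, and the sequences $s$ and $r^{m-1}$ have the same terms.

We now break the $n$-fold symmetry. Move $s_j$ slightly to the right if $n$ divides $j$ and slightly to the left otherwise, obtaining a sequence $\tilde s$ with $\tilde s_{j+n}=\tilde s_j+1$. Make a $C^1$ small smooth change of $x_1$, supported near $s^2$, so that
$$x_1(x_2\cdots x_m(\tilde s_j))=\tilde s_{j+d}+e.$$
The attracting periodic points of $a'$ are now the $\tilde s_j$. The sequences $r^i$ are unchanged, because $s^2$ is disjoint from $r^0$. Hence $\tilde s_0$ and $\tilde s_1$ lie strictly between the same two consecutive terms of $r^{m-1}$. This remains true when $x_1,\dots,x_m$ are replaced by sufficiently $C^1$ close maps of types $\gamma_1,\dots,\gamma_m$.

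Lemma~\ref{stable} gives a generic tuple of complexity $n$ with these entries. Its marking is joined to $\mu'$ through $1$-separated markings, so the tuple lies in $C$ by Propositions~\ref{steepprop}(3) and~\ref{twist}. Its marking is not $m$-interlaced. This contradicts Corollary~\ref{reduce}.
\end{proof}

For the last lemma we use standard generators of $\Gamma$. Flat tuples then become solutions of $\prod_{j=1}^g[a_j,b_j]=T^{\pm e}$ in $G$, where $[a,b]=aba^{-1}b^{-1}$ and the sign depends on the orientation convention.

\begin{lemma}\label{irrational}
If $|e|\le 2g-3$, then any given standard generator is sent to an irrational rotation by some representation with Euler number $e$. Such a representation is not geometric.
\end{lemma}

\begin{proof}
By \cite{EHN}, an element $f\in G$ is a product of $k\ge1$ commutators if $\min(f-\id)<2k-1$ and $\max(f-\id)>1-2k$. By a cyclic permutation, assume the generator is $a_1$ or $b_1$. Send it to an irrational translation, and send its partner to $z\mapsto z+\frac1{10}\sin2\pi z$. Then $a_1b_1-b_1a_1$ takes both signs, and hence so does $[a_1,b_1]^{-1}-\id$. Therefore $T^{\pm e}[a_1,b_1]^{-1}$ is a product of $g-1$ commutators. In a geometric representation, all rotation numbers are rational.
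\end{proof}

We can now assemble the proof of the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
For each divisor $n$ of $2g-2$, each of $\rho_\pm$ has $n^{2g}$ lifts to the $n$-fold cover. All these lifts are distinguished by the Euler number and the rotation numbers of the generators, which are semiconjugacy invariants. By Theorem~\ref{mann}, they lie in distinct connected components, and these components consist of geometric representations.

By Proposition~\ref{list}, every nongeometric representation lies in some $C(e)$ with $|e|\le 2g-3$. By Lemma~\ref{irrational}, each of these $4g-5$ sets contains a nongeometric representation. By Theorem~\ref{mann}, the connected component containing $C(e)$ contains no geometric representation. Its Euler number is constant, so it equals $C(e)$.

Thus the path components listed in Proposition~\ref{list} lie in distinct connected components. They are therefore exactly the connected components, and their number is as stated.
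\end{proof}

\begin{proof}[Proof of Corollary~\ref{folcor}]
Take a representation as in Lemma~\ref{irrational}, and multiply the partner of the chosen generator on the right by $T^t$, $0\le t\le1$. This preserves their commutator. It gives a loop in $C(e)$ whose lift multiplies one generator by $T$. These deck transformations generate $\Z^{2g}$, so the nongeometric flat tuples with Euler number $e$ form a path connected set.

Trivialize the bundle over a wedge of generating loops. Parallel transport then assigns a flat tuple to each horizontal foliation. The suspensions of a path of flat tuples form a circle bundle over $\Sigma\times[0,1]$, and trivializing in the second factor gives a deformation. Two foliations with the same tuple differ by a bundle automorphism whose class in $H^1(\Sigma;\Z)$ is zero, and such an automorphism is isotopic to the identity through bundle automorphisms. The last statement holds because no geometric representation has $e=0$.
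\end{proof}

\begin{proof}[Proof of Corollary~\ref{liecor}]
Along the loop just described, the rotation number of a generator takes every value. This proves the second statement. For the first, when $|e|\le2g-3$ there is a representation into $\PSL$ with Euler number $e$ \cite{Gol}. If it were geometric, it would collapse continuously onto an $n$-fold lift of a Fuchsian representation with $n\ge2$. Some nontrivial M\"obius map would then have at least four fixed points. So this representation lies in $C(e)$.
\end{proof}

\section{Foliations with two approximations}\label{two}

A continuous plane field tangent to a foliation may have integral surfaces that are not leaves. Colin, Kazez and Roberts \cite{CKR} exploit this with tori. In this section we exploit it with an entire second foliation.

Let $M$ be a closed Riemannian 3-manifold, and let $\Phi$ be a smooth flow with generating vector field $Z$. A plane field positively transverse to $\Phi$ is the kernel of a unique 1-form $\omega$ with $\omega(Z)=1$. Let $\F_0$ and $\F_1$ be $C^1$ foliations positively transverse to $\Phi$, with forms $\omega_0$ and $\omega_1$. Say that a form is {\sl $\epsilon$-between} $\omega_0$ and $\omega_1$ if at each point it lies within $\epsilon$ of the segment joining them.

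\begin{lemma}\label{merge}
For every $\epsilon>0$ there are $C^1$ diffeomorphisms $h_0,h_1$, isotopic to the identity and moving each point along its flow line for time less than $\epsilon$, with the following property. The forms of $h_0(\F_0)$ and $h_1(\F_1)$ are $\epsilon$-between $\omega_0$ and $\omega_1$, and differ from each other by less than $\epsilon$.
\end{lemma}

\begin{proof}
Let $R=1+\max(\|\omega_0\|,\|\omega_1\|)$. Cover $M$ by the {\sl cores} $D'\times[-1,1]$ of finitely many embedded cylinders $D\times[-6,6]$. Here $D'\subset\operatorname{int}D$ are round disks centered at $0$, and the height $z$ is a positive multiple of flow time. Take $D$ so small that a graph tangent to a form of norm at most $R$ changes height by less than $1$ across $D$.

It suffices to prove the lemma with the final estimate required on only one core. We can then treat the cores in turn, with much smaller errors. The betweenness condition ensures that later steps preserve the bound $R$ and, up to these errors, the estimates already obtained.

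Fix a cylinder. On $D\times[-5,5]$, let $Y_i$ be the height above $0$ of the plaque of $\F_i$ through a point. Then $Y_i$ is $C^1$, $\partial_zY_i>0$, and $|Y_i-z|<1$. Choose $0<\delta\ll\eta\ll\epsilon$ and smooth functions $\lambda_0:\R\to[0,1]$ and $\lambda_1:\R\to[\eta,1]$ such that
\begin{enumerate}
\item $\lambda_0=0$ on $\delta\Z$ and outside $[-3,3]$,
\item $\lambda_1=1$ outside a subset of $[-3,3]$ of measure less than $\delta$, and
\item $|\lambda_0-\lambda_1|\le\eta$ on $[-2,2]$.
\end{enumerate}
On $[-2,2]$, both functions equal $1$ except for very narrow dips at the points of $\delta\Z$. Let $\G_i$ be defined by the form
$$\lambda_i(Y_0)\,dY_1+(1-\lambda_i(Y_0))\,dY_0 .$$
This form is positive on $Z$, and it is the pullback by $(Y_0,Y_1)$ of a smooth nonsingular form on $\R^2$. So it has local $C^1$ first integrals, and $\G_i$ is a $C^1$ foliation. It agrees with $\F_i$ where $|z|\ge4$, and we extend it by $\F_i$ to the rest of the cylinder. Its normalized form lies on the segment from $\omega_0$ to $\omega_1$. By (3), the normalized forms of $\G_0$ and $\G_1$ differ by $O(\eta)$ on the core.

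The levels $Y_0\in\delta\Z$ are leaves of $\G_0$, so $Y_0$ varies by at most $\delta$ on each leaf of $\G_0$. The foliation $\G_1$ has the first integral $Y_1+w(Y_0)$, where $w'=(1-\lambda_1)/\lambda_1$. So $Y_1$ varies by at most $\delta/\eta$ on each leaf of $\G_1$. Fix $i$, and for $|y|\le5$ write the leaves of $\F_i$ and $\G_i$ through $(0,y)$ as the graphs of $f_y$ and $g_y$. We have shown that $g_y-f_y\to0$ uniformly as $\delta\to0$. Also $g_y=f_y$ for $|y|$ near $5$.

Let $\chi:D\to[0,1]$ be a fixed smooth function that equals $1$ near $D'$ and $0$ near $\partial D$. Let $h_i$ move the graph of $f_y$ vertically onto the graph of $(1-\chi)f_y+\chi g_y$. This is a $C^1$ diffeomorphism supported in the cylinder, and it is isotopic to the identity. The new leaves have slope
$$(1-\chi)\,df_y+\chi\,dg_y+(g_y-f_y)\,d\chi .$$
The last term tends to zero with $\delta$. The slopes $df_y$ and $dg_y$ lie between those of $\F_0$ and $\F_1$ at points whose distance from the new leaf tends to zero. By uniform continuity of $\omega_0$ and $\omega_1$, the new forms are $\epsilon$-between them when $\delta$ is small. On the core, $h_i(\F_i)=\G_i$.
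\end{proof}

\begin{thm}\label{common}
For every $\epsilon>0$ there is a $C^{1,0}$ foliation $\F$, homeomorphic to $\F_1$ and with form $\epsilon$-between $\omega_0$ and $\omega_1$, that has the following property. For both $i=0$ and $i=1$, $T\F$ is a $C^0$ limit of the tangent fields of images of $\F_i$ under $C^1$ diffeomorphisms isotopic to the identity.
\end{thm}

\begin{proof}
Apply Lemma~\ref{merge} repeatedly, each time to the pair just produced, with errors $\epsilon_k$ whose sum is less than $\epsilon$. The forms $\omega_i^k$ obtained at stage $k$ satisfy
$$\|\omega_0^k-\omega_1^k\|<\epsilon_k,\qquad\|\omega_i^{k+1}-\omega_i^k\|<\epsilon_k+\epsilon_{k+1}.$$
Both sequences therefore converge to one continuous form $\omega$. Let $H_k$ be the composition of the first $k$ diffeomorphisms applied to $\F_1$. If each $\epsilon_{k+1}$ is small enough relative to the modulus of continuity of $H_k^{-1}$, then $H_k$ and $H_k^{-1}$ converge uniformly. The limit $H$ is a homeomorphism that moves points along flow lines. Set $\F=H(\F_1)$. Its leaves are locally uniform limits of graphs tangent to $\ker\omega_1^k$, so they are $C^1$ and tangent to $\ker\omega$.
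\end{proof}

\begin{proof}[Proof of Theorem~\ref{nonunique}]
The manifold $M$ carries a smooth Anosov flow $\phi^t$ \cite{Goo}, which is transitive because $M$ is atoroidal \cite{Br}. Its weak foliations $\F^s$ and $\F^u$ are $C^1$ \cite{HP}. They are transversely orientable, since $k$ is odd and so $H^1(M;\Z/2)=0$. By \cite{Mi}, there is a positive contact structure $\xi$ transverse to both the strong stable and the strong unstable line fields. Then $\phi^t_*\xi$ converges uniformly to $T\F^u$ as $t\to\infty$ and to $T\F^s$ as $t\to-\infty$.

Coorient $\xi$, and let $\bar\xi$ denote $\xi$ with the opposite coorientation. Let $\F_1$ be $\F^u$, cooriented as the limit of $\phi^t_*\xi$. Let $\F_0$ be $\F^s$, cooriented as the limit of $\phi^t_*\bar\xi$. These foliations are transverse to each other, so some smooth flow $\Phi$ is positively transverse to both. Let $\F$ be given by Theorem~\ref{common}. A $C^1$ diffeomorphism can be $C^1$ approximated by smooth ones. Hence every neighborhood of $T\F$ contains isotopic copies of both $\xi$ and $\bar\xi$.

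Next we check tautness. Call a path {\sl positive} if it is positively transverse to both $\F_0$ and $\F_1$. If $c$ is positive, then so is $t\mapsto\phi^{\tau(t)}(c(t))$ for any smooth function $\tau$. So the set of points reached by positive paths from a given point $p$, and the set of points from which $p$ is reached, are nonempty, open, and invariant under the Anosov flow. By transitivity they meet. Smoothing and general position give a positive simple closed curve through $p$. Finitely many compact solid tori, each filled by positive closed curves, therefore cover $M$. If $\epsilon$ is small, all these curves are transverse to $\F$. Thus a smooth closed transversal passes through every point, which is tautness in the sense of \cite{KR}.

Finally, consider the contact invariant $c^+(\xi)\in HF^+(-M;\Z/2)$, which lies in $\ker U$. Since copies of $\xi$ approximate a taut foliation, $c^+(\xi)$ has nonzero image in the reduced group \cite{OS,KR}. By \cite{Ghi}, $c^+(\bar\xi)=\iota_*c^+(\xi)$, where $\iota_*$ is the conjugation involution. The large surgery formula, duality, and the calculation for the figure-eight knot in \cite{HM} give the following description. The reduced group of $-M$ has rank one. In the spin$^c$ structure that supports it, $\ker U$ has rank two and $\iota_*$ acts nontrivially on $\ker U$. This involution fixes exactly one nonzero vector of $\ker U$. That vector must be the one in the image of $HF^\infty$, which is zero in the reduced group. Hence $c^+(\bar\xi)\ne c^+(\xi)$, and in particular $\xi$ and $\bar\xi$ are not isotopic.
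\end{proof}

Conway and Min \cite{CM} show that $M$ has exactly two positive tight contact structures up to isotopy. The foliation $\F$ is approximated by both.

\end{document}
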